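\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\E}{\mathcal E}
\newcommand{\DF}{\text{-}\mathrm{DF}}
\newcommand{\DCF}{\text{-}\mathrm{DCF}}
\newcommand{\TCF}{\text{-}\mathrm{TCF}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}

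\title[Differential fields with arbitrary group actions]{Model theory of differential fields\\ with arbitrary group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03C60, 12L12, 12H05, 12H10, 20J05}
\keywords{model companion, differential fields, group actions, Frattini covers, cohomological dimension}

\begin{document}

\begin{abstract}
We determine all groups $G$ for which the theory of $G$-actions on differential fields, in characteristic zero and with $m$ commuting derivations, has a model companion. They are the locally free groups, and the locally finite groups such that for every prime $p$ the quotient $G/O_{p'}(G)$ is finite or is a faithful semidirect product $C_{p^\infty}\rtimes C_e$ with $e\mid p-1$. The same list is obtained for pure fields of any characteristic. In particular, for finitely generated $G$ a model companion exists exactly when $G$ is finite or free. This completes the theorem of Hoffmann and Le\'on S\'anchez on finite groups, and answers three questions of Beyarslan and Kowalski. We also show that in characteristic zero these model companions are all simple, and we determine the supersimple ones.
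\end{abstract}

\maketitle

\section{Introduction}

For a group $G$, one writes $G\TCF$ for the model companion, if there is one, of the theory of fields with an action of $G$. It is known to exist for free groups of finite rank, by work of Chatzidakis and Hrushovski \cite{CH}, Kikyo and Pillay \cite{KP}, and Sj\"ogren \cite{Sjo}; for finite groups, by Sj\"ogren \cite{Sjo} and Hoffmann and Kowalski \cite{HK}; and for $\QQ$, by Medvedev \cite{Med}. Beyarslan and Kowalski \cite{BKtors} settled the case of torsion abelian groups. In the negative direction, Hrushovski showed that it does not exist for $\ZZ\times\ZZ$ (see \cite{Kik}). Beyarslan and Kowalski \cite{BKrare} ruled out the finitely generated groups for which the universal Frattini cover of the profinite completion has a non-small kernel, and Yanagawa \cite{Yan} recently ruled out all groups containing a Baumslag--Solitar group.

\medskip

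Less is known in the presence of derivations. Let $G\DF_{0,m}$ be the theory of fields of characteristic zero with $m$ commuting derivations and an action of $G$ by differential automorphisms. Its model companion $G\DCF_{0,m}$ was constructed for $G=\ZZ$ by Le\'on S\'anchez \cite{LS}, for free groups of finite rank by Le\'on S\'anchez and Moosa \cite{LSM}, and for finite groups by Hoffmann and Le\'on S\'anchez \cite[Theorem 3.8]{HLS}. Section 6 of \cite{HLS} excludes $\ZZ\times\ZZ$ and asks for which groups $G\DCF_{0,m}$ exists.

\medskip

Here we answer that question for all groups. Recall that a group is \emph{locally free} (\emph{locally finite}) if all its finitely generated subgroups are free (finite). For a locally finite group $G$, let $O_{p'}(G)$ be its largest normal subgroup without elements of order $p$. We write $C_n$ for the cyclic group of order $n$ and $C_{p^\infty}$ for the Pr\"ufer $p$-group.

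\begin{theorem}\label{main}
Let $G$ be a group and $m\in\NN$. The theory $G\DF_{0,m}$ has a model companion if and only if one of the following holds:
\begin{enumerate}
\item[(a)] $G$ is locally free;
\item[(b)] $G$ is locally finite and, for every prime $p$, the group $G/O_{p'}(G)$ is either finite or isomorphic to $C_{p^\infty}\rtimes C_e$, where $e$ divides $p-1$ and $C_e$ acts faithfully.
\end{enumerate}
The same criterion holds for the theory of pure fields with a $G$-action, in any fixed characteristic or with the characteristic left unspecified.
\end{theorem}

The theorem is new already for $m=0$. It has the following consequences, both for $G\DCF_{0,m}$ and for $G\TCF$.
\begin{enumerate}
\item[(i)] For finitely generated $G$, the model companion exists if and only if $G$ is finite or free.
\item[(ii)] If it exists for $G$, then it exists for every subgroup of $G$.
\item[(iii)] For abelian $G$, it exists if and only if $G$ embeds in $\QQ$, or $G$ is torsion and each primary component is finite or Pr\"ufer.
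\end{enumerate}
These give positive answers to Questions 4.6, 4.8 and 4.11 of \cite{BKrare}. Moreover, $G\DCF_{0,m}$ is simple whenever it exists, so the non-simple NSOP$_1$ examples contemplated at the end of \cite{HLS} do not occur.

\medskip

The main step is to show that, if the model companion exists, then every infinite finitely generated subgroup $H$ of $G$ is free. Such a subgroup may have no nontrivial finite quotient and no element of infinite order, and then the obstructions of \cite{BKrare} and \cite{Yan} say nothing. We study instead the multiplicative group of a saturated model as a $\ZZ H$-module. Saturation forces certain cohomology groups with coefficients in this module to be finite. The Kummer sequence at a large prime then shows that $H$ has cohomological dimension at most one over $\QQ$, and a theorem of Dunwoody \cite{Dun} applies.

\medskip

Section \ref{prelim} contains the background on existential closedness and on Frattini covers. In Section \ref{companion} we axiomatise the model companion in cases (a) and (b), and in Section \ref{obstruct} we show that there are no other cases. Section \ref{properties} deals with absolute Galois groups and simplicity. In Section \ref{final} we deduce (i)--(iii) and give some examples.

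\medskip

\noindent{\bf Conventions.} We take $0\in\NN$. Throughout, $q$ is zero or a prime, $m\in\NN$, and \emph{$m=0$ if $q>0$}. Differential fields have characteristic $q$ and a set $\Delta$ of $m$ commuting derivations. The letter $p$ denotes a prime. Homomorphisms between profinite groups are continuous.

\section{Algebraic preliminaries}\label{prelim}

\subsection{Existential closedness}
A \emph{$G$-differential field} is a differential field on which $G$ acts by differential automorphisms. When $m=0$ we call it a \emph{$G$-field}. The language is that of differential rings with a unary function symbol for each $g\in G$, and the resulting theory is $G\DF_{q,m}$. This theory is inductive, so it has a model companion $G\DCF_{q,m}$ precisely when its existentially closed (e.c.) models form an elementary class.

\begin{definition}
Let $K$ be a $G$-differential field.
\begin{enumerate}
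\item $K$ is \emph{pseudo-existentially closed} (p.e.c.) if it is existentially closed in every $G$-differential field extension which is regular as an extension of fields.
\item $K$ is \emph{$G$-closed} if the action of $G$ extends to no proper algebraic extension of $K$.
\end{enumerate}
\end{definition}

For pure fields, the notion of p.e.c.\ and part (3) of the next lemma are due to Hrushovski; see \cite[Section 2.1]{BKtors}, which also contains part (2). For finite $G$, part (4) is in \cite[Lemma 4.11]{HLS}.

\begin{lemma}\label{basic}
Let $K$ be a $G$-differential field.
\begin{enumerate}
\item If $K$ is p.e.c., then the action is faithful. If $K$ is $G$-closed, then $K$ is perfect.
\item $K$ is e.c.\ if and only if it is p.e.c.\ and $G$-closed.
\item If $K$ is p.e.c., then it is p.e.c.\ as an $H$-differential field for every $H\leqslant G$. Conversely, if this holds for all finitely generated $H\leqslant G$, then $K$ is p.e.c.
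\item If $K$ is e.c., then its field of constants $K^\Delta$ is an e.c.\ $G$-field.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The action is faithful on the regular extension $K(x_g:g\in G)$, where the $x_g$ are algebraically independent constants and $hx_g=x_{hg}$. This gives the first claim. The second holds because every action extends to the perfect closure.

(2) In characteristic zero, derivations extend uniquely to an algebraic extension, so they commute with any extension of the action. Hence e.c.\ implies $G$-closed, and it clearly implies p.e.c. Conversely, a $G$-closed field is perfect and relatively algebraically closed in each of its $G$-differential extensions. So all these extensions are regular.

(3) Let $L/K$ be a regular $H$-differential extension, and let $T\ni 1$ be a set of representatives of $G/H$. For $t\in T$ let $L_t=\{[a]_t:a\in L\}$ be a copy of $L$, made into a differential $K$-algebra by $c\mapsto[t^{-1}c]_t$. Each $L_t/K$ is regular. So the differential $K$-algebra $\bigotimes_{t\in T}L_t$ is a domain, and its fraction field $M$ is regular over $K$. If $gt=t'h$ with $t,t'\in T$ and $h\in H$, put $g[a]_t=[ha]_{t'}$. This is a differential isomorphism $L_t\to L_{t'}$ which agrees with $g$ on $K$. These maps make $M$ a $G$-differential extension of $K$ that contains $L=L_1$ as an $H$-differential subfield. As $K$ is existentially closed in $M$, it is so in $L$. The converse holds because a formula mentions only finitely many elements of $G$.

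(4) We may assume $q=0$. Then $K$ is regular over $C=K^\Delta$. Given a $G$-field extension $L/C$, the ring $K\otimes_CL$ is therefore a domain. Give its fraction field the diagonal action and the derivations induced by $\delta\otimes1$, for $\delta\in\Delta$. A quantifier-free $G$-field formula over $C$ with a solution in $L$ has a solution in the constants of this extension of $K$, and hence in $C$.
\end{proof}

A differential field is \emph{PAC-differential} if it is p.e.c.\ for the trivial group. For $m=0$ this means that it is PAC \cite[Proposition 11.3.5]{FJ}.

\begin{fact}\label{pac}
The class of PAC-differential fields is elementary, and its members are PAC fields \textup{(}see \cite{LST} or \cite[Remark 4.7]{HLS}; for $m=0$ and unspecified characteristic, see \cite[Section 11.3]{FJ}\textup{)}. The absolute Galois group of a PAC field is projective \cite[Theorem 11.6.2]{FJ}.
\end{fact}

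The case $m=0$ of the following lemma appears in \cite[Section 8]{BKmel}.

\begin{lemma}\label{finitepec}
Let $H$ be finite. An $H$-differential field $K$ is p.e.c.\ if and only if the action is faithful and the field of invariants $K^H$ is PAC-differential.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(1) we may assume the action is faithful, so that $K$ is Galois over $F=K^H$ with group $H$. If $F'/F$ is a regular differential extension, then $K\otimes_FF'$ is a regular $H$-differential field extension of $K$, with field of invariants $F'$. Every regular $H$-differential extension $L/K$ arises in this way. Indeed, $L=K\otimes_FL^H$ by Galois descent, and $L^H\otimes_FK^{\alg}=L\otimes_KK^{\alg}$ is a domain.

It remains to see that $K$ is existentially closed in $K\otimes_FF'$ if and only if $F$ is existentially closed in $F'$. The forward implication holds because the invariants are quantifier-free definable. For the other, take coordinates with respect to a basis of $K/F$. In these coordinates the ring operations, the derivations and the action on $K\otimes_FF'$ are given by differential polynomials over $F$.
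\end{proof}

Suppose that $G$ acts faithfully on a perfect field $K$. Let $\E$ be the group of automorphisms of $K^{\alg}$ which extend some element of $G$. Restriction gives an exact sequence
$$1\longrightarrow\gal(K)\longrightarrow\E\overset{\pi}{\longrightarrow}G\longrightarrow1 .$$
With the topology of pointwise convergence, $\E$ is a Hausdorff topological group. The fibres of $\pi$ are compact, being cosets of $\gal(K)$. For finite $H\leqslant G$ we have $\pi^{-1}(H)=\gal(K^H)$. The next observation comes from \cite[Section 3]{BKrare}.

\begin{lemma}\label{dense}
Let $K$ be e.c. If $S$ is a subgroup of $\E$ with $\pi(S)=G$, then $S\cap\gal(K)$ is dense in $\gal(K)$.
\end{lemma}

\begin{proof}
The group $S\cap\gal(K)$ is normal in $S$, so its fixed field carries an action of $S/(S\cap\gal(K))=G$. Since $K$ is $G$-closed, this fixed field is $K$.
\end{proof}

\subsection{Frattini covers}
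An epimorphism of profinite groups $\Gamma\to H$ is a \emph{Frattini cover} if no proper closed subgroup of $\Gamma$ maps onto $H$. The use of these covers for fields with group actions goes back to \cite{Sjo}. We need the following standard results; see \cite[Chapters 17 and 22]{FJ} and \cite[I.3.3, I.3.4, I.4.2]{Ser}.

\begin{fact}\label{frat}
Let $H$ be a finite group and $\Gamma$ a profinite group.
\begin{enumerate}
\item Every epimorphism $\Gamma\to H$ restricts to a Frattini cover on some closed subgroup of $\Gamma$.
\item There is a Frattini cover $\widetilde H\to H$ with $\widetilde H$ projective, unique up to isomorphism. Every Frattini cover of $H$ is a quotient of it over $H$. Its kernel $N_H$ is pronilpotent and topologically finitely generated.
\item The Sylow $p$-subgroups of a projective group are free pro-$p$. A closed subgroup of a free pro-$p$ group is free pro-$p$. An open subgroup of index $i$ in a free pro-$p$ group of finite rank $r$ has rank $1+i(r-1)$.
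\item If the Sylow $p$-subgroups of $\Gamma$ are free pro-$p$, then every homomorphism $\Gamma\to H$ lifts along every epimorphism of profinite groups $\Gamma'\to H$ with pro-$p$ kernel.
\end{enumerate}
\end{fact}

\begin{definition}
For a finite group $H$, let $d_p(H)$ be the rank of the Sylow $p$-subgroup of $N_H$. For a locally finite group $G$, put
$$d_p(G)=\sup\{d_p(H):H\leqslant G\text{ finite}\}\in\NN\cup\{\infty\}.$$
\end{definition}

The two definitions agree for finite groups, by Lemma \ref{ranks}(1) below. Let $\widetilde H_p$ be the quotient of $\widetilde H$ by the product of the Sylow $\ell$-subgroups of $N_H$ for $\ell\neq p$. Then $\widetilde H_p\to H$ is a Frattini cover whose kernel is free pro-$p$ of rank $d_p(H)$, and the Sylow $p$-subgroups of $\widetilde H_p$ are free pro-$p$.

\begin{lemma}\label{onto}
Let $\Gamma$ be a profinite group whose Sylow $p$-subgroups are free pro-$p$, and let $\Gamma\to H$ be an epimorphism onto a finite group, with kernel $M$. There is a homomorphism $\varphi:M\to C_p^{\,d_p(H)}$ which is surjective on $S\cap M$ for every closed subgroup $S\leqslant\Gamma$ that maps onto $H$.
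\end{lemma}

\begin{proof}
Lift $\Gamma\to H$ to $\psi:\Gamma\to\widetilde H_p$, and let $P$ be the kernel of $\widetilde H_p\to H$. Then $\psi^{-1}(P)=M$. For $S$ as in the statement, the Frattini property gives $\psi(S)=\widetilde H_p$, so $\psi(S\cap M)=P$. Compose $\psi|_M$ with an epimorphism $P\to C_p^{\,d_p(H)}$.
\end{proof}

\begin{corollary}\label{lower}
If $K$ is an e.c.\ $G$-differential field and $H\leqslant G$ is finite, then $K$ has a Galois extension with group $C_p^{\,d_p(H)}$.
\end{corollary}

\begin{proof}
By Lemmas \ref{basic} and \ref{finitepec} and Fact \ref{pac}, the group $\Gamma=\gal(K^H)$ is projective. Apply Lemma \ref{onto} with $S=\Gamma$.
\end{proof}

We now show that condition (b) of Theorem \ref{main} says exactly that all the $d_p(G)$ are finite. Let $1\leqslant k\leqslant\infty$ and $e\mid p-1$. The group $\aut(C_{p^k})$ has a unique subgroup of order $e$, given by the $e$-th roots of unity in $\ZZ_p$. From now on $C_{p^k}\rtimes C_e$ denotes the corresponding semidirect product. It has a unique subgroup of order $p$, whose centraliser is $C_{p^k}$.

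The number $d_p(H)$ is the dimension of the $p$-Frattini module of $H$. Parts (3) and (4) below are essentially due to Griess and Schmid \cite{GS}; we include short proofs.

\begin{lemma}\label{ranks}
Let $H$ be finite, $d=d_p(H)$ and $\overline H=H/O_{p'}(H)$.
\begin{enumerate}
\item If $H'\to H$ is a homomorphism of finite groups whose kernel has order prime to $p$, then $d_p(H')\leqslant d$.
\item $d=0$ if and only if $p\nmid|H|$.
\item $d=1$ if and only if $\overline H\cong C_{p^k}\rtimes C_e$ for some $k\geqslant1$ and $e\mid p-1$.
\item If $d\geqslant2$, then $|\overline H|\leqslant|\GL_d(\FF_p)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be the kernel of $\widetilde H_p\to H$.

(1) The Sylow $p$-subgroups of the fibre product $\widetilde H_p\times_HH'$ embed in $\widetilde H_p$, so they are free pro-$p$. The projection onto $H'$ has kernel $P$. By Lemma \ref{onto}, $P$ maps onto $C_p^{\,d_p(H')}$.

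(2) If $p\nmid|H|$, apply (1) to $H\to1$. If $d=0$, the Sylow $p$-subgroups of $H=\widetilde H_p$ are finite and free pro-$p$, hence trivial.

(3) The epimorphism $\ZZ_p\rtimes C_e\to C_{p^k}\rtimes C_e$ and Lemma \ref{onto} give $d_p(C_{p^k}\rtimes C_e)\leqslant1$. With (1) and (2), this proves the implication from right to left.

Suppose $d=1$. Let $U$ be a Sylow $p$-subgroup of $H$, nontrivial by (2), and let $Q$ be its preimage in $\widetilde H_p$. As $P\cong\ZZ_p$, Fact \ref{frat}(3) gives $Q\cong\ZZ_p$, and so $U\cong C_{p^k}$ with $k\geqslant 1$. The group $H$ acts on $P$ through a character $\chi:H\to\ZZ_p^\times$ which is trivial on $U$. Thus $\chi(H)$ is cyclic of some order $e\mid p-1$. If $h\in H$ normalises $U$, then a lift of $h$ acts on $Q$ by a scalar, which must be $\chi(h)$. So $h$ acts on $U$ by $\chi(h)$.

In particular, $U$ is central in its normaliser in $\ker\chi$. By Burnside's theorem, $\ker\chi$ has a normal $p$-complement $O$, and $O$ is normal in $H$. By the Frattini argument, the normaliser of $U$ in $H$ maps onto $H/\ker\chi$. Hence $H/O$ has the normal subgroup $\ker\chi/O\cong U$, on which the quotient $C_e$ acts faithfully. By the Schur--Zassenhaus theorem, $H/O\cong C_{p^k}\rtimes C_e$. This group has no nontrivial normal subgroup of order prime to $p$, so $O=O_{p'}(H)$.

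(4) Let $\Phi(P)$ be the Frattini subgroup of $P$. It suffices to show that the kernel of the action of $H$ on $P/\Phi(P)\cong\FF_p^d$ has no element $x$ of order $p$. If it had one, the preimage $Q$ of $\langle x\rangle$ in $\widetilde H_p$ would be free pro-$p$ of a rank $r$ with $d-1=p(r-1)$, so that $r<d$. But $Q/\Phi(P)$ is a central extension of a cyclic group, hence abelian, and it contains $C_p^d$. This forces $r\geqslant d$.
\end{proof}

\begin{proposition}\label{groups}
Let $G$ be locally finite. Then $d_p(G)<\infty$ if and only if $G/O_{p'}(G)$ is finite or isomorphic to $C_{p^\infty}\rtimes C_e$ for some $e\mid p-1$.
\end{proposition}

\begin{proof}
Suppose $G/O_{p'}(G)$ has one of these forms. Every finite subgroup of $G$ maps, with kernel of order prime to $p$, into one fixed finite group in the first case, and into some finite $C_{p^k}\rtimes C_e$ in the second. So $d_p(G)<\infty$ by Lemma \ref{ranks}(1) and (3).

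Conversely, suppose $d=d_p(G)<\infty$. For finite subgroups $H\leqslant H'$ of $G$ we have $H\cap O_{p'}(H')\leqslant O_{p'}(H)$, and so
\begin{equation}\label{orders}
|\overline H|\leqslant[H:H\cap O_{p'}(H')]\leqslant|\overline{H'}|.
\end{equation}
We claim that there is a finite $H_0\leqslant G$ such that
\begin{equation}\label{coherent}
H\cap O_{p'}(H')=O_{p'}(H)\qquad\text{whenever }H_0\leqslant H\leqslant H'.
\end{equation}
If the orders $|\overline H|$ are bounded, choose $H_0$ with $|\overline{H_0}|$ maximal and use \eqref{orders}. Otherwise choose $H_0$ with $|\overline{H_0}|>|\GL_d(\FF_p)|$. By \eqref{orders} and Lemma \ref{ranks}, $\overline H$ has the form $C_{p^k}\rtimes C_e$ for all finite $H\geqslant H_0$. For $H_0\leqslant H\leqslant H'$, the image of $H$ in $\overline{H'}$ contains the unique subgroup $C$ of order $p$. Both $C$ and the image of $O_{p'}(H)$ are normal in the image of $H$, and their orders are coprime, so they commute. The centraliser of $C$ is a $p$-group, so the image of $O_{p'}(H)$ is trivial. This proves \eqref{coherent}.

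By \eqref{coherent}, the groups $O_{p'}(H)$ with $H\geqslant H_0$ form a directed family with union $O_{p'}(G)$, and $G/O_{p'}(G)$ is the directed union of the corresponding groups $\overline H$. In the bounded case this union is finite. In the unbounded case, the Sylow $p$-subgroups of the $\overline H$ are cyclic, normal and of unbounded order, so their union is a normal subgroup $W\cong C_{p^\infty}$. Choose $\overline H\cong C_{p^k}\rtimes C_e$ with $e$ maximal. Then $C_e$ is a complement to $W$ and acts faithfully on it.
\end{proof}

\section{The model companion}\label{companion}

\subsection{Locally free groups}
This case reduces quickly to that of free groups. As in Medvedev's treatment of $\QQ$ \cite{Med}, the model companion is the union of those of the finitely generated subgroups.

\begin{fact}\label{free}
Let $H$ be a free group of finite rank. Then $H\DCF_{0,m}$ exists \textup{(}\cite{LSM}, and \cite{McG} for trivial $H$\textup{)}, and so does $H\TCF$ \textup{(}\cite{KP}, \cite[Theorem 16]{Sjo}\textup{)}.
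\end{fact}

\begin{theorem}\label{locfree}
Let $G$ be locally free. Then every e.c.\ $G$-differential field is algebraically closed. The union of the theories $H\DCF_{q,m}$, over all finitely generated $H\leqslant G$, is the model companion of $G\DF_{q,m}$.
\end{theorem}

\begin{proof}
Let $K$ be e.c. Consider the compact space $\prod_{g\in G}\pi^{-1}(g)$ of set-theoretic sections $s$ of $\pi:\E\to G$. Each condition $s(g)s(h)=s(gh)$ is closed. Any finitely many of them can be met, because $\pi$ splits over every free subgroup of $G$. So some section $s$ is a homomorphism, and Lemma \ref{dense} applied to $s(G)$ shows that $\gal(K)$ is trivial. As $K$ is perfect, it is algebraically closed. By Lemma \ref{basic}(2) and (3), $K$ is then e.c.\ as an $H$-differential field for every $H\leqslant G$.

Conversely, a model of the union is e.c., because each formula belongs to the language of some finitely generated subgroup.
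\end{proof}

\subsection{Locally finite groups}
In this subsection $G$ is locally finite. Our axioms are of the Galois-theoretic kind used in \cite{Sjo} and \cite{BKtors}, but they constrain only the absolute Galois group of the field itself.

\begin{definition}\label{axioms}
Assume that $d_p(G)<\infty$ for all $p$. Let $T_G$ be the theory of the $G$-differential fields $K$ such that
\begin{enumerate}
\item[(A1)] the action is faithful, and $K^H$ is PAC-differential for every finite $H\leqslant G$;
\item[(A2)] $K$ is perfect, and every finite Galois extension of $K$ has a nilpotent Galois group;
\item[(A3)] for every $p$, the field $K$ has no Galois extension with group $C_p^{\,d_p(G)+1}$.
\end{enumerate}
\end{definition}

These conditions are first-order. For (A1) this follows from Fact \ref{pac}, since $K^H$ is definable. For (A2) and (A3), recall that having a Galois extension with a given finite group is expressed by a sentence in the language of rings.

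The next lemma is the upper bound that matches Corollary \ref{lower}.

\begin{lemma}\label{upper}
Let $K$ be an e.c.\ $G$-differential field. Every finite quotient of $\gal(K)$ is a quotient of $N_H$ for some finite $H\leqslant G$.
\end{lemma}

\begin{proof}
For each finite $H\leqslant G$, choose a closed subgroup $S_H\leqslant\pi^{-1}(H)$ such that $S_H\to H$ is a Frattini cover. By Fact \ref{frat}(2), the group $M_H=S_H\cap\gal(K)$ is a quotient of $N_H$. For $g\in H$ choose a lift $s_H(g)\in S_H$.

Since $G$ is locally finite, there is an ultrafilter $\mathcal F$ on the set of its finite subgroups which contains $\{H:g\in H\}$ for every $g\in G$. Let $s(g)$ be the limit of $s_H(g)$ along $\mathcal F$ in the compact space $\pi^{-1}(g)$. By Lemma \ref{dense}, the group generated by the $s(g)$ meets $\gal(K)$ in a dense subgroup.

Let $\rho:\gal(K)\to Q$ be an epimorphism onto a finite group, and let $x\in Q$. By density, there are a group word $w$ and $g_1,\dots,g_n\in G$ such that
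$$w(g_1,\dots,g_n)=1\quad\text{and}\quad\rho\big(w(s(g_1),\dots,s(g_n))\big)=x.$$
If $H$ contains all the $g_i$, then $w(s_H(g_1),\dots,s_H(g_n))\in M_H$. These elements converge along $\mathcal F$ to $w(s(g_1),\dots,s(g_n))$. Hence $\{H:x\in\rho(M_H)\}\in\mathcal F$. As $Q$ is finite, some $H$ satisfies $\rho(M_H)=Q$.
\end{proof}

\begin{theorem}\label{locfin}
Let $G$ be locally finite with $d_p(G)<\infty$ for all $p$. Then $T_G$ is the model companion of $G\DF_{q,m}$.
\end{theorem}

\begin{proof}
By Lemmas \ref{basic}(3) and \ref{finitepec}, condition (A1) is equivalent to being p.e.c. An e.c.\ model also satisfies (A2) and (A3), by Lemmas \ref{basic} and \ref{upper}, because $N_H$ is pronilpotent and its Sylow $p$-subgroup has rank at most $d_p(G)$.

It remains to show that a model $K$ of $T_G$ is $G$-closed. Suppose that the action extends to a field $L$ with $K\subsetneq L\subseteq K^{\alg}$. By (A2), $\gal(L)$ is a proper closed subgroup of the pronilpotent group $\gal(K)$. So for some $p$ there is an epimorphism $\chi:\gal(K)\to C_p$ which is trivial on $\gal(L)$.

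Choose a finite $H\leqslant G$ with $d_p(H)=d_p(G)$. The group $\gal(K^H)$ is projective by (A1). Its closed subgroup $\gal(L^H)$ maps onto $H$ and meets $\gal(K)$ in $\gal(L)$. Lemma \ref{onto} gives a homomorphism $\varphi:\gal(K)\to C_p^{\,d_p(G)}$ which is surjective on $\gal(L)$. Then
$$(\varphi,\chi):\gal(K)\longrightarrow C_p^{\,d_p(G)}\times C_p$$
is surjective, contradicting (A3).
\end{proof}

\section{Obstructions to a model companion}\label{obstruct}

In this section $G$ is an arbitrary group, and \emph{we assume that $G\DCF_{q,m}$ exists}. Put $\lambda=|G|+\aleph_0$ and $\kappa=(2^\lambda)^+$.

\subsection{Boundedness}
A field is \emph{bounded} if it has only finitely many separable extensions of each finite degree. The proof of the next proposition is the argument of Beyarslan and Kowalski for \cite[Theorem 3.7]{BKrare}.

\begin{proposition}\label{bounded}
Every $\kappa$-saturated e.c.\ $G$-differential field $K$ is bounded, and likewise for $G$-fields. In particular, every model of $G\DCF_{q,m}$ is bounded.
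\end{proposition}

\begin{proof}
Lift each element of $G$ to $\E$, and apply Lemma \ref{dense} to the group generated by the lifts. We find that $\gal(K)$ has a dense subgroup of size at most $\lambda$. So it has at most $2^\lambda$ homomorphisms to each finite symmetric group, and $K$ has at most $2^\lambda$ extensions of each degree $n$. The relation $K[X]/(f)\cong_KK[X]/(f')$ is a definable equivalence relation on the monic irreducible polynomials of degree $n$. It has fewer than $\kappa$ classes, hence finitely many by saturation. The last claim follows because boundedness is preserved by elementary equivalence.
\end{proof}

\begin{corollary}\label{necfin}
If $G$ is locally finite, then $d_p(G)<\infty$ for all $p$.
\end{corollary}

\begin{proof}
Otherwise, by Corollary \ref{lower}, a model of $G\DCF_{q,m}$ would have infinitely many cyclic extensions of degree $p$.
\end{proof}

\subsection{The multiplicative group as a module}
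Give the algebraic closure of the prime field the trivial action and the zero derivations, and embed it in a $\kappa$-saturated model of $G\DCF_{q,m}$. For the rest of this section, $K$ is the field of constants of that model, and derivations play no further role. By Lemma \ref{basic}(4) and Proposition \ref{bounded}, $K$ is a bounded $\kappa$-saturated e.c.\ $G$-field. It contains all roots of unity, and $G$ fixes them.

Let $H$ be an \emph{infinite finitely generated} subgroup of $G$. By Lemma \ref{basic}(3), $K$ is a p.e.c.\ $H$-field. Put $R=\ZZ H$, and regard $D=K^\times$ as a left $R$-module, written multiplicatively. For modules, ``torsion'' and ``torsion-free'' refer to the underlying abelian group. The torsion submodule $\mu$ of $D$ is countable.

\begin{lemma}\label{extend}
Let $A\subseteq B$ be countable $R$-modules with $B/A$ torsion-free. Every $R$-homomorphism $f:A\to D$ extends to an $R$-homomorphism $B\to D$ whose kernel is contained in $A$.
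\end{lemma}

\begin{proof}
Let $P$ be the pushout of $f$ and the inclusion $A\subseteq B$. It is an $R$-module containing $D$, with $P/D\cong B/A$. Using the ring homomorphism $\ZZ[D]\to K$ induced by $D\subseteq K$, form the $K$-algebra
$$\Lambda=K\otimes_{\ZZ[D]}\ZZ[P].$$
The group $H$ acts diagonally on $\Lambda$, extending its action on $K$. Any set of representatives of $P/D$ is a $K$-basis of $\Lambda$. So $P$ embeds $H$-equivariantly in $\Lambda^\times$, by a map which is the identity on $D$.

A finitely generated subgroup of $P/D$ is free abelian. Its preimage in $P$ therefore has the form $D\times\ZZ^r$, and spans a Laurent polynomial ring over $K$ inside $\Lambda$. Thus $\Lambda$ is a directed union of Laurent polynomial rings. It is a domain, and its fraction field $L$ is a regular $H$-field extension of $K$.

The map $B\to P\to L^\times$ gives a solution in $L$ of the following countable system in the variables $(x_b)_{b\in B}$:
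$$x_{b+b'}=x_bx_{b'},\qquad x_{hb}=h(x_b),\qquad x_a=f(a),\qquad x_c\neq1,$$
where $b,b'\in B$, $h\in H$, $a\in A$ and $c\in B\setminus A$. Every finite part has a solution in $K$, since $K$ is p.e.c. By saturation, so does the whole system.
\end{proof}

\begin{lemma}\label{divisible}
The group $D$ is divisible.
\end{lemma}

\begin{proof}
As $K$ is perfect, it suffices to show that $D=D^p$ for $p\neq q$. By boundedness and Kummer theory, $D/D^p$ is finite. The kernel $H_0$ of the action of $H$ on $D/D^p$ has finite index, so it is infinite and has a finite generating set $s_1,\dots,s_n$. Consider the homomorphism of left $R$-modules
$$\iota:R\to R^n,\qquad r\mapsto\big(r(s_1-1),\dots,r(s_n-1)\big).$$
It is injective modulo every prime $\ell$. Indeed, if $r\in\FF_\ell H$ satisfies $rs_i=r$ for all $i$, then its support is a finite union of cosets of the infinite group $H_0$, and being finite it is empty. It follows that $\iota$ is injective. Its cokernel is torsion-free, since $\ell v=\iota(r)$ implies $r\in\ell R$ and hence $v\in\im\iota$.

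Let $a\in D$. By Lemma \ref{extend}, there is an $R$-homomorphism $R^n\to D$ sending $\iota(1)$ to $a$. If $x_1,\dots,x_n$ are the images of the standard basis, then
$$a=\prod_{i=1}^n s_i(x_i)/x_i.$$
Each factor lies in $D^p$, because $s_i\in H_0$.
\end{proof}

For an $R$-module $F$ write $F^*=\Hom_R(F,D)$, and for a homomorphism $\alpha$ write $\alpha^*$ for the induced map. If $F$ is free of rank $n$, we identify $F^*$ with the definable group $(K^\times)^n$. Evaluation at any fixed element of $F$ is then a definable map $F^*\to D$.

The next lemma is the heart of the proof. Part (2) says that $\QQ H$ is a coherent ring, and is analogous to the theorem of Eklof and Sabbagh \cite{ES} that the theory of modules over a ring has a model companion only if the ring is coherent. Part (1) is what will bound the cohomological dimension.

\begin{lemma}\label{key}
Let $\alpha:F_1\to F_0$ be a homomorphism of free $R$-modules of finite rank. There are a free $R$-module $F_2$ of finite rank and a homomorphism $\beta:F_2\to F_1$ with $\alpha\beta=0$, such that
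\begin{enumerate}
\item $\ker\beta^*/\im\alpha^*$ is finite;
\item $\ker\alpha/\im\beta$ is torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y=\im\alpha^*$, a definable subgroup of $F_1^*$. Let $Z\supseteq Y$ be the group of those $f\in F_1^*$ which are trivial on $\ker\alpha$.

\medskip

\noindent{\bf Claim.} $[Z:Y]\leqslant2^{\aleph_0}$.

\begin{proof}[Proof of Claim]
Put $A=\im\alpha$ and identify $Z$ with $A^*$. Then $Y$ consists of the maps which extend to $R$-homomorphisms $F_0\to D$. Let $A'/A$ be the torsion submodule of $F_0/A$. By Lemma \ref{divisible}, each $f\in Z$ extends to a homomorphism \emph{of abelian groups} $\hat f:A'\to D$. Fix one, and put
$$c_f(h,a)=h\big(\hat f(a)\big)\big/\hat f(ha)\qquad(h\in H,\ a\in A').$$
For fixed $h$, this is a homomorphism in $a$ which is trivial on $A$. As $A'/A$ is torsion, $c_f$ takes its values in $\mu$. The sets $H$, $A'$ and $\mu$ are countable, so there are at most $2^{\aleph_0}$ possibilities for $c_f$.

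If $c_{f_1}=c_{f_2}$, then $\hat f_1/\hat f_2:A'\to D$ is an $R$-homomorphism. Since $F_0/A'$ is torsion-free, it extends to $F_0$ by Lemma \ref{extend}. Hence $f_1/f_2\in Y$.
\end{proof}

List the elements of $\ker\alpha$ as $v_1,v_2,\dots$, allowing repetitions, and let
$$Z_n=\{f\in F_1^*:f(v_1)=\dots=f(v_n)=1\}.$$
These definable groups form a decreasing chain with intersection $Z$. Let $X$ be a set of representatives of $Z/Y$, so $|X|<\kappa$ by the Claim. If every index $[Z_n:Y]$ were infinite, then the conditions
$$x\in Z_n\quad(n\geqslant1),\qquad x\notin fY\quad(f\in X)$$
would be finitely satisfiable. By saturation they would have a solution in $K$, which is absurd. So $e=[Z_n:Y]$ is finite for some $n$. Let $F_2=R^n$, and let $\beta$ send the standard basis to $v_1,\dots,v_n$. Then $\ker\beta^*=Z_n$, which gives (1).

For (2), let $T/\im\beta$ be the torsion submodule of $F_1/\im\beta$. Lemma \ref{extend}, applied to the trivial map $T\to D$, gives $f\in F_1^*$ with kernel exactly $T$. Then $f\in Z_n$, so $f^e\in Y\subseteq Z$. Thus every $v\in\ker\alpha$ satisfies $f(ev)=1$, that is, $ev\in T$. Hence $\ker\alpha\subseteq T$.
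\end{proof}

\begin{proposition}\label{cdone}
The augmentation ideal $I$ of $\QQ H$ is a projective $\QQ H$-module.
\end{proposition}

\begin{proof}
Let $V$ be a finitely presented left $\QQ H$-module. We first show that
\begin{equation}\label{tor}
\Tor_2^{\QQ H}(\QQ,V)=0.
\end{equation}
Clearing denominators, write $V=\QQ\otimes_\ZZ\coker\alpha_1$, where $\alpha_1:F_1\to F_0$ is a map of free $R$-modules of finite rank. Two applications of Lemma \ref{key} give a complex
$$F_\bullet:\qquad F_3\xrightarrow{\ \alpha_3\ }F_2\xrightarrow{\ \alpha_2\ }F_1\xrightarrow{\ \alpha_1\ }F_0$$
of free $R$-modules of finite rank. For an $R$-module $M$, let $\mathcal H^i(M)$ be the $i$-th cohomology group of $\Hom_R(F_\bullet,M)$. By Lemma \ref{key}(1), the groups $\mathcal H^1(D)$ and $\mathcal H^2(D)$ are finite. By Lemma \ref{key}(2), the complex $\QQ\otimes_\ZZ F_\bullet$ is the beginning of a free resolution of $V$.

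Choose a prime $p\neq q$ which divides neither $|\mathcal H^1(D)|$ nor $|\mathcal H^2(D)|$. The $p$-th roots of unity in $K$ form a copy of the trivial module $\FF_p$. So by Lemma \ref{divisible} there is an exact sequence of $R$-modules $0\to\FF_p\to D\xrightarrow{p}D\to0$. The $F_i$ are free, so it induces an exact sequence
$$\mathcal H^1(D)\xrightarrow{\ p\ }\mathcal H^1(D)\longrightarrow\mathcal H^2(\FF_p)\longrightarrow\mathcal H^2(D)\xrightarrow{\ p\ }\mathcal H^2(D).$$
The two outer maps are bijective, and hence $\mathcal H^2(\FF_p)=0$.

Let $n$ be the rank of $F_2$. Let $M_2$ and $M_3$ be the integer matrices obtained by applying the augmentation $R\to\ZZ$ to the matrices of $\alpha_2$ and $\alpha_3$. The vanishing of $\mathcal H^2(\FF_p)$ gives
$$n=\rk_{\FF_p}M_2+\rk_{\FF_p}M_3\leqslant\rk_\QQ M_2+\rk_\QQ M_3.$$
The left side of \eqref{tor} has dimension $n-\rk_\QQ M_2-\rk_\QQ M_3$, so \eqref{tor} follows.

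Every module is a filtered colimit of finitely presented ones. Hence $\Tor_1^{\QQ H}(I,V)\cong\Tor_2^{\QQ H}(\QQ,V)=0$ for all left modules $V$, and $I$ is flat as a right module. Using the anti-automorphism $h\mapsto h^{-1}$, it is also flat as a left module. Finally, let $h_1,\dots,h_r$ generate $H$. Lemma \ref{key}(2), applied to the map $R^r\to R$ which sends the standard basis to $h_1-1,\dots,h_r-1$, shows that $I$ is finitely presented. A finitely presented flat module is projective.
\end{proof}

\subsection{Freeness}
We use Dunwoody's extension of the Stallings--Swan theorem; see \cite{Dun} or \cite[Chapter IV]{DD}.

\begin{fact}\label{dunwoody}
Let $\Gamma$ be a group such that the augmentation ideal of $\QQ\Gamma$ is projective. Then $\Gamma$ acts on a tree with finite vertex stabilisers. Consequently $\Gamma$ is virtually free if it is finitely generated, and free if it is torsion-free.
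\end{fact}

\begin{theorem}\label{necfree}
If $G\DCF_{q,m}$ exists, then every infinite finitely generated subgroup $H$ of $G$ is free. Hence $G$ is locally finite or locally free.
\end{theorem}

\begin{proof}
By Proposition \ref{cdone} and Fact \ref{dunwoody}, it suffices to show that $H$ is torsion-free. Suppose $H$ has an element of prime order $p$. As $d_p(C_p)=1$, Corollary \ref{lower} gives a cyclic extension of $K$ of degree $p$. If $p\neq q$, this contradicts Lemma \ref{divisible} by Kummer theory.

Suppose $p=q$, and put $\wp(x)=x^p-x$. By boundedness and Artin--Schreier theory, the group $K/\wp(K)$ is finite and nonzero. The group $H$ is infinite and virtually free, so it has an element $g$ of infinite order. Replacing $g$ by a power, we may assume that it acts trivially on $K/\wp(K)$. For $a\in K$, the rule $g(x)=x+a$ extends the action of $\langle g\rangle$ to the rational function field $K(x)$. Since $K$ is p.e.c.\ as a $\langle g\rangle$-field, we have $a=g(b)-b$ for some $b\in K$, and so $a\in\wp(K)$. Thus $K=\wp(K)$, a contradiction.

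If $G$ is not locally finite, then each finitely generated subgroup of $G$ lies in an infinite finitely generated one, and is therefore free by the Nielsen--Schreier theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(q,m)$ be as in our conventions. If (a) or (b) holds, then $G\DCF_{q,m}$ exists by Theorem \ref{locfree}, or by Proposition \ref{groups} and Theorem \ref{locfin}. Conversely, if it exists, then (a) or (b) holds by Theorem \ref{necfree}, Corollary \ref{necfin} and Proposition \ref{groups}.

It remains to treat pure fields of unspecified characteristic. If $G\TCF$ exists, then adding the axioms of characteristic zero gives $G\DCF_{0,0}$. Conversely, for $m=0$ the axioms in Section \ref{companion} do not depend on $q$, except for those which specify the characteristic. Omitting the latter gives $G\TCF$.
\end{proof}

\section{Model theoretic properties}\label{properties}

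In this section $q=0$, the group $G$ satisfies (a) or (b) of Theorem \ref{main}, and $K$ is a model of $G\DCF_{0,m}$. In case (a) the field $K$ is algebraically closed, by Theorem \ref{locfree}. In case (b) its absolute Galois group is as follows.

\begin{proposition}
If $G$ is locally finite, then $\gal(K)$ is the direct product, over all primes $p$, of free pro-$p$ groups of rank $d_p(G)$.
\end{proposition}

\begin{proof}
By (A1) for the trivial subgroup and by (A2), the group $\gal(K)$ is projective and pronilpotent. So it is the product of its Sylow subgroups, and these are free. Their ranks are given by (A3) and Corollary \ref{lower}.
\end{proof}

\begin{theorem}
The complete theory of the $G$-differential field $K$ is simple. It is supersimple if and only if $G$ is finite or infinite cyclic.
\end{theorem}

\begin{proof}
By \cite[Proposition 6.2]{HLS}, for any group $G$ a model of $G\DCF_{0,m}$ is simple if and only if its underlying field is bounded. So simplicity follows from Proposition \ref{bounded}. Supersimplicity is proved in \cite[Section 4]{HLS} for finite $G$ and in \cite{LS} for $G=\ZZ$.

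In the remaining cases, $G$ is not finitely generated or is free of rank at least two. Either way it contains a strictly increasing chain $H_0<H_1<\cdots$ of finitely generated subgroups. Adjoin to $K$ algebraically independent constants indexed by $G/H_i$ and permuted by $G$. This extension has an element fixed by $H_i$ but not by $H_{i+1}$, so $K$ has one too. The definable $\QQ$-vector spaces $K^{H_0}\supsetneq K^{H_1}\supsetneq\cdots$ then form an infinite chain of groups, each of infinite index in its predecessor. No such chain exists in a supersimple theory \cite[Chapter 5]{Wag}.
\end{proof}

\section{Final remarks}\label{final}

\subsection{The questions of Beyarslan and Kowalski}
Call a group $G$ \emph{companionable} if $G\TCF$ exists. By Theorem \ref{main}, this is equivalent to the existence of $G\DCF_{0,m}$ for one, or for every, $m$.

\begin{corollary}\
\begin{enumerate}
\item A finitely generated group is companionable if and only if it is finite or free.
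\item Subgroups of companionable groups are companionable.
\item An abelian group is companionable if and only if it embeds in $\QQ$, or it is torsion and each primary component is finite or Pr\"ufer. Equivalently, it contains none of the groups $\ZZ\times\ZZ$, $\ZZ\times C_p$, $\bigoplus_{\NN}C_p$ and $C_p\times C_{p^\infty}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is immediate from Theorem \ref{main}. For (2), use Proposition \ref{groups}: local freeness, local finiteness and finiteness of $d_p$ all pass to subgroups. For (3), the locally free abelian groups are the subgroups of $\QQ$, and for torsion abelian $G$ the quotient $G/O_{p'}(G)$ is the $p$-primary component. The reformulation is \cite[Remark 1.2(1)]{BKtors} for torsion groups. An abelian group which is not torsion embeds in $\QQ$ exactly when it contains neither $\ZZ\times\ZZ$ nor any $\ZZ\times C_p$.
\end{proof}

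\subsection{Examples}
Condition (b) allows infinite groups which are not locally nilpotent, or not even solvable. For instance, $A_5\times C_{7^\infty}$ is companionable, while $A_5\times C_{5^\infty}$ is not. The semidirect product of $C_{p^\infty}$ by an involution acting by inversion is companionable exactly when $p$ is odd. On the negative side, no group containing an infinite finitely generated torsion group is companionable. This covers the Tarski monsters, which were noted in \cite{BKrare} to escape the criterion given there.

\end{document}
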